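\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\ccl}{\mathrm{ccl}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tw}{\mathrm{tw}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{Complete minors in graphs without sparse cuts or flat walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a $7$-connected graph of bounded degree, the order of a largest complete minor is determined by the cuts, up to a polylogarithmic factor. It is the square root of the largest total weight that can be placed on the vertices, none receiving more than its degree, so that every cut with $k$ edges has a side of weight at most $k^2$. This fails for $6$-connected graphs, but holds for all bounded-degree graphs without a large flat wall.

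It follows that in such graphs the isoperimetric inequality of the planar grid already forces a complete minor of order $\sqrt n/\mathrm{polylog}\,n$, that treewidth $w$ forces every graph with $w/\mathrm{polylog}\,n$ vertices and edges as a minor, and that the Hadwiger number can be approximated within a polylogarithmic factor in polynomial time.
\end{abstract}

\section{Introduction}

A \emph{model} of a graph $F$ in a graph $G$ is a family of disjoint connected sets $T_x\subseteq V(G)$, $x\in V(F)$, called \emph{branch sets}, with an edge between $T_x$ and $T_y$ whenever $xy\in E(F)$. If a model exists then $F$ is a \emph{minor} of $G$, written $F\prec G$. The largest $t$ with $K_t\prec G$ is the \emph{contraction clique number} $\ccl(G)$, also known as the Hadwiger number.

Many conditions are known to make $\ccl(G)$ large. The classical one is large average degree \cite{Kos,Tho}. Another is the absence of sparse cuts, studied by Alon, Seymour and Thomas \cite{AST}, Plotkin, Rao and Smith \cite{PRS}, and Krivelevich and Sudakov \cite{KS}. Krivelevich and Nenadov \cite{KN} proved that an $n$-vertex graph with maximum degree $d$ and good edge expansion has $\ccl(G)=\Omega(\sqrt{nd/\log d})$. Li, Xu and Zhou \cite{LXZ} recently showed that a Cheeger constant of order $d$ is enough for this. The conjecture from \cite{AST} that every graph has a balanced separator of size $O(\ccl(G)\sqrt n)$ has also just been proved, by Lin \cite{Lin} and by Conroy, Le and Spalding-Jamieson \cite{CLS}.

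These bounds are tight for expanders, but for other graphs they can be off by a power of $n$. For instance, the three-dimensional grid has a complete minor of order $\Theta(\sqrt n)$ \cite{Wood}, whereas the optimal separator theorem finds only $\Omega(n^{1/6})$. We ask for a condition on cuts which is necessary as well as sufficient.

Let $G=(V,E)$ be a graph. For $S\subseteq V$ write $\bar S=V\setminus S$ and $\partial(S)=e(S,\bar S)$. Given $\kappa\in[1,2]$, we call a function $\mu\colon V\to\mathbb R$ a \emph{$\kappa$-linked weighting} if $0\le\mu(v)\le\deg(v)$ for every $v$ and
\[
\min\{\mu(S),\mu(\bar S)\}\le\partial(S)^\kappa\qquad\text{for every }S\subseteq V.
\]
Define
\[
\sigma(G)=\max\left\{\sqrt{\mu(V)}\colon\mu\text{ is a $2$-linked weighting of }G\right\}.
\]
The exponent $2$ has a simple explanation. At most $k$ branch sets can cross a cut with $k$ edges, and they account for only about $k^2$ adjacencies beyond it. This makes $\sigma(G)$ an upper bound on the order of magnitude of $\ccl(G)$. Our main result says that under a mild local assumption there is essentially no other obstruction.

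\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $G$ be a $4$-connected graph with $n$ vertices, minimum degree at least $7$ and maximum degree at most $\Delta$. Then
\[
\frac{\sigma(G)}{(\Delta\log n)^C}\le\ccl(G)\le\sqrt2\,\sigma(G)+1.
\]
\end{theorem}

In particular, the theorem applies to all $7$-connected graphs. The number $7$ is best possible: the triangular lattice on a square torus is $6$-regular and $6$-connected, has $\sigma=\Theta(\sqrt n)$, and has no $K_8$ minor. Adding a vertex adjacent to all others makes it $7$-connected, so the loss has to be polynomial in $\Delta$.

What goes wrong on the torus is that large pieces of it are planar. Such pieces are captured by the \emph{flat walls} of Robertson and Seymour \cite{RS}, whose definition we recall in Section \ref{sec:walls}. They turn out to be the only exception.

\begin{theorem}\label{thm:flat}
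There is an absolute constant $C$ such that the following holds for all $n,\Delta\ge3$ and $r\ge5$. If $G$ has $n$ vertices, maximum degree at most $\Delta$ and no flat $r$-wall, then
\[
\frac{\sigma(G)}{(r\Delta\log n)^C}\le\ccl(G)\le\sqrt2\,\sigma(G)+1.
\]
\end{theorem}

The planar grid shows that the loss has to be polynomial in $r$. Both theorems follow from a statement about general minors. Call a graph \emph{$\kappa$-separable} if it has maximum degree at most $3$ and its vertices can be ordered so that every interval of $s$ consecutive vertices sends at most $40s^{1/\kappa}$ edges to the rest.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that the following holds. Let $G$ be as in Theorem \ref{thm:flat}, let $\kappa\in[1,2]$, and let $\mu$ be a $\kappa$-linked weighting of $G$. Then every $\kappa$-separable graph with at most $\mu(V)/(r\Delta\log n)^C$ vertices is a minor of $G$.
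\end{theorem}

\subsection{Applications}

In the following corollaries $G$ is as in Theorem \ref{thm:main} and $C$ is an absolute constant. They also hold for $G$ as in Theorem \ref{thm:flat}, with $r\Delta\log n$ in place of $\Delta\log n$.

The first one shows that very little expansion is needed for a complete minor almost as large as in an expander. Recall that the Cheeger constant $h(G)$ is the minimum of $\partial(S)/|S|$ over non-empty sets $S$ with $|S|\le n/2$.

\begin{corollary}\label{cor:iso}
If $0<\eps\le1$ and $\partial(S)\ge\eps\sqrt{|S|}$ whenever $|S|\le n/2$, then $\ccl(G)\ge\eps\sqrt n/(\Delta\log n)^C$. Moreover, in all cases $\ccl(G)\ge\sqrt{h(G)\,n}/(\Delta\log n)^C$.
\end{corollary}
\begin{proof}
The constant weightings $\mu\equiv\eps^2$ and $\mu\equiv h(G)$, respectively, are $2$-linked.
\end{proof}

Under the first assumption, which the planar grid satisfies, the separator theorem gives only a constant lower bound. The second statement concerns the dependence of $\ccl(G)$ on $h(G)$, a problem raised at the end of \cite{KN}. The separator theorem gives $\Omega(h(G)\sqrt n/\Delta)$, so for bounded degree and small $h(G)$ we gain a factor of almost $h(G)^{-1/2}$.

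Bounded-degree expanders contain all graphs with $\Omega(n/\log n)$ vertices and edges as minors \cite{CN,Kri}; the first result of this type is due to Kleinberg and Rubinfeld \cite{KR}. In our setting the treewidth $\tw(G)$ takes over the role of $n$, however small it is compared with $n$.

\begin{corollary}\label{cor:tw}
Every graph with at most $\tw(G)/(\Delta\log n)^C$ vertices and edges is a minor of $G$.
\end{corollary}
\begin{proof}
The graph $G$ has a set $W$ of $\Omega(\tw(G))$ vertices such that any two disjoint subsets of $W$ of the same size $s$ are joined by $s$ disjoint paths (see \cite{HW}). Its indicator function is $1$-linked. A graph with at most $m$ vertices and $m$ edges is a minor of a subcubic graph with at most $3m$ vertices, and all subcubic graphs are $1$-separable. Now apply Lemma \ref{lem:seven} and Theorem \ref{thm:general}.
\end{proof}

This is optimal up to the factor $(\Delta\log n)^C$, because a cubic expander with $m$ edges has treewidth $\Omega(m)$.

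Finally, the best polynomial-time approximation of $\ccl(G)$ in general graphs that we know of has ratio $O(\sqrt n)$ \cite{ALW}. Since Theorem \ref{thm:main} is two-sided, it gives a much better ratio.

\begin{corollary}\label{cor:alg}
The number $\ccl(G)$ can be approximated within a factor of $(\Delta\log n)^C$ in polynomial time.
\end{corollary}
\begin{proof}
It suffices to approximate $\sigma(G)$, and we may assume that $G$ is connected. Compute the tree $\mathcal T$ from Theorem \ref{thm:racke}, with congestion $\beta=O(\log^3n)$. For a node $u$ and an edge $e$ of $\mathcal T$, let $S_e$ be the set of leaves which $e$ separates from $u$. Maximise $\mu(V)$ subject to $0\le\mu\le\deg$ and $\mu(S_e)\le\partial(S_e)^2$ for all $e$. Let $\tau$ be the largest value of this linear program over all $u$. Any $2$-linked weighting is feasible when $u$ is its centroid, so $\tau\ge\sigma(G)^2$.

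Conversely, let $\mu$ be feasible for some $u$, and let $S\subseteq V$. A flow from $S$ to $\bar S$ in $\mathcal T$ has value at most $\beta\,\partial(S)$. Hence $S$ can be separated from $\bar S$ in $\mathcal T$ by edges of total capacity at most $\beta\,\partial(S)$. The corresponding sets $S_e$ cover $S$ or $\bar S$, which therefore has weight at most $\beta^2\partial(S)^2$. So $\mu/\beta^2$ is $2$-linked, and $\tau\le\beta^2\sigma(G)^2$.
\end{proof}

\section{Preliminaries}

Logarithms are natural unless a base is shown. Two vertex sets are \emph{adjacent} if some edge joins them. A \emph{separation} of a graph $J$ is a pair $(A,B)$ with $A\cup B=V(J)$ and no edge between $A\setminus B$ and $B\setminus A$; its \emph{order} is $|A\cap B|$. In multigraphs, edges are counted with multiplicity. The line graph of $H$ is denoted by $L(H)$.

We begin with the easy half of Theorems \ref{thm:main} and \ref{thm:flat}.

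\begin{lemma}\label{lem:upper}
Every graph $G$ satisfies $\ccl(G)\le\sqrt2\,\sigma(G)+1$.
\end{lemma}
\begin{proof}
Take a model of $K_t$ with $t\ge2$. For each pair of branch sets select an edge between them, and put weight $1$ on one of its ends. We show that the resulting weighting $\mu$, of total weight $\binom t2$, is $2$-linked.

Let $k=\partial(S)$. If $k\ge t/2$ then the lighter side has weight at most $t^2/4\le k^2$. So let $k<t/2$. Suppose that $a$ branch sets lie in $S$, that $a'$ lie in $\bar S$, and that the remaining $k'\le k$ are split. If $a,a'\ge1$ then $k\ge k'+aa'\ge t-1$, which is false. So we may assume $a=0$. A selected edge with an end in $S$ then crosses the cut or joins two split branch sets. Hence $\mu(S)\le k+\binom k2\le k^2$.
\end{proof}

\begin{lemma}\label{lem:grid}
If $t$ is a power of $2$, then some $2$-separable graph with $2t^2$ vertices has a $K_t$ minor.
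\end{lemma}
\begin{proof}
Take two copies of the vertex set of the $t\times t$ grid. Put the horizontal edges on the first copy and the vertical edges on the second, and join the two copies of each point. The rows and columns form a model of $K_{t,t}$, and $K_t\prec K_{t,t}$.

Order the points recursively, one quadrant after another, and keep the two copies of a point together. An interval of $s$ vertices consists of at most two single vertices and of dyadic squares of side $2^i\le\sqrt{s/2}$, at most six for each $i$. Such a square sends out at most $4\cdot2^i$ edges. The total is at most $6+48\sqrt{s/2}\le40\sqrt s$.
\end{proof}

The next lemma is a rooted form of a result of Robertson and Seymour \cite[Section 5]{RS}. We include their argument, adapted to the statement we need.

\begin{lemma}\label{lem:rooted}
Let $Z\subseteq V(J)$, and let $T_1,\dots,T_m$ be disjoint non-empty subsets of $V(J)$, where $m\ge2|Z|>0$. Suppose that
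\begin{enumerate}[(i)]
\item each $T_i$ is connected, or has a vertex of $Z$ in each of its components, and
\item any two of the sets are adjacent, unless both meet $Z$.
\end{enumerate}
Call a separation $(A,B)$ \emph{relevant} if $Z\subseteq A$ and some $T_i$ lies in $B\setminus A$. If $(A,B)$ is a relevant separation of minimum order, then $J[B]$ contains disjoint, connected and pairwise adjacent sets $R_v\ni v$, one for each $v\in A\cap B$.
\end{lemma}
\begin{proof}
We use induction on $|V(J)|+|E(J)|$, and may assume $A\cap B\neq\emptyset$. Conditions (i) and (ii) are inherited by $J[B]$, $A\cap B$ and the sets $T_i\cap B$. A relevant separation $(A',B')$ there yields a relevant separation $(A\cup A',B')$ of $J$ of the same order. So we may assume that $(A,B)=(Z,V(J))$.

Suppose that another relevant separation $(A',B')$, with $A'\ne Z$, has order $|Z|$. Then $B'\ne V(J)$, and induction gives the required sets for $A'\cap B'$ in $J[B']$. By Menger's theorem we can extend them to $Z$ by disjoint paths in $J[A']$. Assume from now on that there is no such separation.

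Edges inside $Z$ can be deleted. Any other edge which does not join two different sets $T_i$ can be contracted. Indeed, a relevant separation of order less than $|Z|$ in the contracted graph would lift to one of order $|Z|$ with both ends of the edge in $A'$, so with $A'\ne Z$.

We are left with the case where every edge joins two different sets $T_i$. Each $T_i$ is then a subset of $Z$ or a single vertex outside $Z$, and the latter vertices form a clique $Q$ with $|Q|\ge|Z|$. If some $Z_0\subseteq Z$ had fewer than $|Z_0|$ neighbours, then $(Z\cup N(Z_0),V(J)\setminus Z_0)$ would be relevant of order less than $|Z|$. So by Hall's theorem $Z$ can be matched into $Q$, and the matched pairs are the sets $R_v$.
\end{proof}

We also need Karger's sampling theorem \cite{Kar}, in a form which allows some dependence.

\begin{lemma}\label{lem:sample}
Let $H$ be a $\lambda$-edge-connected multigraph with at most $n$ vertices. Keep each edge with probability at least $p$, in such a way that among any $k$ edges there are at least $k/\nu$ which are kept independently. If $p\lambda/\nu\ge100\log n$, then with probability at least $1-n^{-2}$ every cut keeps at least a $p/(2\nu)$ fraction of its edges.
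\end{lemma}
\begin{proof}
By Chernoff's bound, a cut of size $k\ge j\lambda$ fails with probability at most $e^{-pk/(8\nu)}\le n^{-12j}$. There are at most $n^{2j+2}$ cuts of size less than $(j+1)\lambda$ \cite{Kar}. Sum over $j\ge1$.
\end{proof}

\subsection{Flat walls}\label{sec:walls}

An \emph{$r$-wall} $W$ is a subdivision of the hexagonal grid with $r$ rows and $r$ columns, as in \cite{KTW}. We always take $r\ge5$. The rows are disjoint paths, and so are the columns. The outermost rows and columns form a cycle $P$, the \emph{perimeter}, which carries four \emph{corners} $c_1,\dots,c_4$ in cyclic order. A \emph{subwall} is a wall formed by consecutive rows and consecutive columns. It is \emph{inner} if it avoids $P$.

Let $W$ be a subgraph of $J$. The \emph{interior} of $W$ is the vertex set of the component of $J-V(P)$ which contains $W-V(P)$. The \emph{compass} consists of $P$ and all edges with an end in the interior. The wall is \emph{flat} in $J$ if, for some choice of corners, its compass has no \emph{cross}, that is, no two disjoint paths from $c_1$ to $c_3$ and from $c_2$ to $c_4$. This is the definition from \cite{RS}, except that chords of $P$ are left out of the compass. Walls which are flat in the sense of \cite{KTW}, or of its correction \cite{Arn}, are flat in this sense.

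We use two structural results. Part (a) below is the flat wall theorem with the bounds of Kawarabayashi, Thomas and Wollan \cite{KTW}. Part (b) is the linear grid theorem of Gorsky, Stamoulis, Thilikos and Wiederrecht \cite{GSTW}.

\begin{theorem}\label{thm:walls}
There is an absolute constant $c_0\in\mathbb N$ such that the following holds for all $t\ge2$ and $r,R\ge5$.
\begin{enumerate}[(a)]
\item Let $W$ be an $R$-wall in $J$, where $R\ge t^{c_0}r$. Then either $J$ contains a model of $K_t$ in which every branch set meets at least $t$ rows of $W$, or $J-Y$ contains a flat $r$-wall for some $Y$ with $|Y|\le t^{c_0}$.
\item Every graph with no $K_t$ minor and with treewidth at least $t^{c_0}R$ contains an $R$-wall.
\end{enumerate}
\end{theorem}

The following facts are standard.

\begin{lemma}\label{lem:subwall}
Let $W$ be a flat wall in $J$. Every inner subwall $W'$ is flat, and its compass meets $W$ only in $W'$. Disjoint inner subwalls have disjoint interiors.
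\end{lemma}
\begin{proof}
Let $P'$ be the perimeter of $W'$. Following rows and then $P$, we find disjoint paths $L_1,\dots,L_4$ in $W$, where $L_i$ joins the corner $c_i'$ of $W'$ to $c_i$ and otherwise avoids $W'$.

Suppose that the compass of $W'$ meets $W-V(W')$. Then some path $Q$, with no inner vertex in $W$, joins $W'-V(P')$ to $W-V(W')$. Continue $Q$ in the connected graph $W-V(W')$ until it first meets some $L_i$, say $L_2$. Join $c_1$ to $c_3$ using $L_1$, the arc of $P'$ through $c_2'$, and $L_3$. Join $c_2$ to $c_4$ using $L_2$, $Q$, $W'-V(P')$, the inside of the other arc, and $L_4$. This is a cross for $W$, a contradiction.

It follows that a cross for $W'$ would extend along the paths $L_i$ to a cross for $W$, so $W'$ is flat. Finally, if $W'$ and $W''$ are disjoint, then the interior of $W'$ is connected and avoids $W''$. If it met the interior of $W''$ it would lie inside it, which is impossible as that interior avoids $W'$.
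\end{proof}

\begin{lemma}\label{lem:seven}
If a $4$-connected graph with $n$ vertices and minimum degree at least $7$ has a flat $r$-wall, then $r=O(\log n)$.
\end{lemma}
\begin{proof}
Let $W_0$ be the wall, and let $W_i$ be the subwall left after removing $i$ outer layers. Write $P_i$, $I_i$ and $K_i$ for the perimeter, interior and compass of $W_i$. By the two paths theorem \cite{Sey}, there is a set $A\subseteq V(K_0)$ containing no corner such that $K_0-A$ is planar and each component of $K_0[A]$ has at most three neighbours in $K_0$.

Suppose that such a component $X$ meets $K_1$. By $4$-connectivity $X\not\subseteq I_0$, so $X$ meets both $P_0$ and $P_1$. The cycle $P_0$ contains two neighbours of $X$, so $P_1$ contains at most one, and thus $V(P_1)\subseteq X\cup N(X)$. But then each of the four disjoint paths from $P_1$ to the corners of $W_0$ contains a neighbour of $X$, a contradiction.

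Hence $K_i$ is planar for $i\ge1$, and Euler's formula gives $7|I_i|\le6(|I_i|+|P_i|)$. By Lemma \ref{lem:subwall} we get $|I_{i-1}|\ge|I_i|+|P_i|\ge\frac76|I_i|$, so there are only $O(\log n)$ layers.
\end{proof}

\subsection{Flows}

A multigraph $F$ on the vertex set of $H$ is \emph{fractionally routable with congestion $\beta$} if one can simultaneously send a unit of flow between the ends of each edge of $F$, with at most $\beta$ units on every edge of $H$. It is \emph{routable} if its edges can be replaced by edge-disjoint paths in $H$.

\begin{theorem}[R\"acke \cite{Rac}; polynomial time by \cite{HHR}]\label{thm:racke}
Let $H$ be a connected multigraph with at most $n$ vertices. One can find in polynomial time a tree $\mathcal T$ with leaf set $V(H)$ which has the following property. Give each edge of $\mathcal T$ the capacity $\partial_H(S)$, where $S$ is the set of leaves on one side of it. Then all demands between leaves which can be routed in $\mathcal T$ within these capacities can be fractionally routed in $H$ with congestion $O(\log^3n)$.
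\end{theorem}

\begin{theorem}\label{thm:flows}
Let $H$ be a connected multigraph with at most $n$ edges, and let $F$ be a multigraph on $V(H)$.
\begin{enumerate}[(a)]
\item \textup{\cite{AR,LLR}} If $\partial_F(S)\le\partial_H(S)$ for all $S$, then $F$ is fractionally routable with congestion $O(\log n)$.
\item \textup{(Rao and Zhou \cite{RZ})} If $H$ has edge-connectivity $\Omega(\log^5n)$ and $F$ is fractionally routable with congestion $1$, then a subgraph of $F$ with at least $e(F)/(\log n)^{O(1)}$ edges is routable.
\end{enumerate}
\end{theorem}

In (b), parallel edges and repeated terminals can be removed by replacing each vertex with a clique of polynomial size. Applying (b) repeatedly, each time to fresh edges, routes all the demands.

\begin{lemma}\label{lem:route}
There is an absolute constant $c_2\in\mathbb N$ such that the following holds whenever the integer $\ell$ is at least a sufficiently large constant times $\log n$. Let $H$ be an $\ell^{c_2}$-edge-connected multigraph with at most $n$ edges. Then $V(H)$ has an ordering such that $F$ is routable whenever $\partial_F(I)\le\partial_H(I)/\ell^{c_2}$ for all intervals $I$.
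\end{lemma}
\begin{proof}
Fix $a\in\mathbb N$ such that Theorem \ref{thm:flows}(b) holds with edge-connectivity $\ell^a$ and with $e(F)/\ell^a$ routed edges. Put $c_2=2a+6$. Order $V(H)$ by a depth-first search of the tree from Theorem \ref{thm:racke}, so that every tree edge cuts off an interval. That theorem gives $\partial_F(S)\le\ell^{3-c_2}\partial_H(S)$ for all $S$. In particular $e(F)\le n$.

Colour the edges of $H$ independently at random with $k=\ell^{a+1}$ colours, and note that $k\le\ell^{c_2}\le n$. By Lemma \ref{lem:sample}, in some colouring every colour class has at least a $1/(2k)$ fraction of every cut. Each class is then $\ell^a$-edge-connected, and by Theorem \ref{thm:flows}(a) it routes $F$ fractionally with congestion $1$. Use the classes in turn, each to route an $\ell^{-a}$ fraction of the remaining edges of $F$. At most $ne^{-\ell}<1$ edges remain.
\end{proof}

Our last tool is the confluent flow theorem of Chen, Kleinberg, Lov\'asz, Rajaraman, Sundaram and Vetta \cite{CKL}.

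\begin{theorem}\label{thm:confluent}
Consider a digraph with at most $n$ sinks and with a positive supply at each of the other vertices. Suppose that all supplies can be sent to the sinks by a flow in which each vertex handles at most $\Phi$ units. Then the vertices can be partitioned into trees, each directed towards one sink and having total supply at most $(1+\log n)\Phi$.
\end{theorem}

\section{Proof of Theorem \ref{thm:general}}

We show that a graph without flat walls behaves like the line graph of a highly edge-connected multigraph with approximately the same cuts. In a line graph, vertex-disjoint paths correspond to edge-disjoint paths, and Lemma \ref{lem:route} applies. Contracting well-linked clusters in order to raise the edge-connectivity is an idea of Andrews \cite{And}; our choice of clusters is close to that of Chuzhoy \cite{Chu}. In those papers, paths may overlap inside a cluster. Branch sets may not, and the following lemma is what allows us to separate them.

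Throughout this section $G=(V,E)$ is connected and has at most $n$ vertices, maximum degree at most $\Delta$ and no flat $r$-wall. We put
\[
\ell=\lceil C_0\,r\Delta\log n\rceil,
\]
where $C_0$ is a sufficiently large absolute constant. When a set $X\subseteq V$ is understood, we write $\omega(A)=e(A,V\setminus X)$ for $A\subseteq X$. We say that $X$ is \emph{well-linked} if it is connected and
\[
e(A,X\setminus A)\ge\min\{\omega(A),\omega(X\setminus A)\}/\ell\qquad\text{for all }A\subseteq X.
\]

\begin{lemma}\label{lem:key}
Let $c_1=14c_0+17$, and let $z\ge\ell$ be an integer. Suppose that $X$ is well-linked, that $\partial(X)\ge z^{c_1}$, and that $X$ is partitioned into connected sets $Y_1,\dots,Y_j$ with $\omega(Y_i)>z^3$. Let $Z_i\subseteq Y_i$ be non-empty sets with $\sum_i|Z_i|\le z$. Then $G[X]$ contains a model of $K_j$ whose $i$-th branch set contains $Z_i$.
\end{lemma}

The idea is as follows. If $\partial(X)=k$ then $G[X]$ has treewidth almost linear in $k$. Without a large complete minor it would contain almost $k^2$ flat walls with disjoint interiors, and the $k$ edges leaving $X$ cannot spoil all of them. Some care is needed to make sure that the complete minor is not hidden behind a small cut.

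\begin{proof}
Let $J=G[X]$ and $k=\partial(X)$. All boundaries $\partial$ are taken in $G$. Partition $X$ into sets $Y$ with $\partial(Y)\le z^4$, called \emph{crumbs}, so as to minimise $\sum\partial(Y)$. Splitting crumbs into their components, we may assume that they are connected. We claim that
\begin{equation}\label{eq:crumbs}
\text{every $S\subseteq X$ with $\partial(S)\le z^4$ meets at most $2z^4$ crumbs.}
\end{equation}
At most $z^4$ crumbs meet both $S$ and its complement. Among the subsets of $S$ which contain all crumbs lying in $S$, choose $S'$ with $\partial(S')$ minimum. For any other crumb $Y$ we have $\partial(S'\setminus Y)\ge\partial(S')$. The inequality $\partial(S'\setminus Y)+\partial(Y\setminus S')\le\partial(S')+\partial(Y)$ then gives $\partial(Y\setminus S')\le\partial(Y)$. So $S'$ and the sets $Y\setminus S'$ form another admissible partition, and minimality yields $\sum_{Y\subseteq S}\partial(Y)\le\partial(S')\le z^4$. Every crumb has $\partial(Y)\ge1$, and \eqref{eq:crumbs} follows.

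Next we find a model of a complete graph of order at least $2z$ in $J$ with the following property:
\begin{equation}\label{eq:visible}
\begin{minipage}{0.82\textwidth}
if $(A,B)$ is a separation of $J$ of order at most $z$ and $B\setminus A$ contains a branch set, then $B\setminus A$ meets more than $2z^4$ crumbs.
\end{minipage}
\end{equation}
Let $J_0$ be obtained from $J$ by contracting the crumbs. If $J_0$ has a complete minor of order $z^5$, lift its model to $J$. When one branch set lies in $B\setminus A$, so do all those which avoid $A\cap B$. This gives \eqref{eq:visible}.

Suppose then that $J_0$ has no such minor. There is a set of at most $\tw(J_0)+1$ crumbs whose removal leaves only components with $\omega\le k/2$. These components and the removed crumbs can be divided into two classes, each with $\omega\ge k/3$. Every edge between the classes meets a removed crumb. Since $X$ is well-linked, $(\tw(J_0)+1)z^4\ge k/(3\ell)$, and so $\tw(J_0)\ge k/z^6$. By Theorem \ref{thm:walls}(b), $J_0$ contains an $R$-wall with $R=\lfloor k/z^{5c_0+6}\rfloor>2z^4$. Replace each of its vertices by a minimal tree in the corresponding crumb. This gives an $R$-wall $W$ in $J$ in which every row meets at least $R$ crumbs.

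Apply Theorem \ref{thm:walls}(a) to $W$ with $t=2z$. In the first outcome, a branch set in $B\setminus A$ meets $2z$ rows. One of them avoids $A\cap B$ and so lies in $B\setminus A$, which gives \eqref{eq:visible}.

In the second outcome, $J-Y$ contains a flat $r'$-wall, where $|Y|\le z^{2c_0}$ and $r'\ge k/z^{7c_0+7}$. This wall has at least
\[
\left(\frac{r'}{2r}\right)^2\ge\frac{k^2}{z^{14c_0+16}}>2k
\]
disjoint inner $r$-subwalls. By Lemma \ref{lem:subwall} they are flat in $J-Y$ and have disjoint interiors. At most $k+\Delta|Y|\le2k$ vertices of $J-Y$ have a neighbour outside $J-Y$, so one of these interiors contains no such vertex. The corresponding subwall has the same compass in $G$ as in $J-Y$. It is therefore flat in $G$, contrary to our assumption. This establishes \eqref{eq:visible}.

Now apply Lemma \ref{lem:rooted} to the model and to $Z=\bigcup_iZ_i$. We obtain a relevant separation $(A,B)$ of order at most $z$, and sets $R_v\subseteq B$ for $v\in A\cap B$. At most $z\Delta$ edges join $A$ to $B\setminus A$, so $\omega(A)\le z^3$ or $\omega(B\setminus A)\le z^3$. In the latter case $\partial(B\setminus A)\le z^4$, and \eqref{eq:crumbs} contradicts \eqref{eq:visible}. Thus $\omega(A)\le z^3$, and no $Y_i$ is contained in $A$. As $Y_i$ is connected, every component of $Y_i\cap A$ meets $A\cap B$. The sets
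\[
(Y_i\cap A)\cup\bigcup_{v\in Y_i\cap A\cap B}R_v\qquad(1\le i\le j)
\]
form the required model.
\end{proof}

The proof of the theorem has four steps. First we contract $G$ to an auxiliary multigraph $\Gamma$ in which sets of polylogarithmic volume expand. We then cover $\Gamma$ by small complete minors, sample edges to obtain a line graph, and embed the desired minor there.

\begin{proof}[Proof of Theorem \ref{thm:general}]
The weighting $\mu$ is supported on one component, so we may assume that $G$ is connected. Set
\begin{gather*}
\lambda=\ell^{c_2+1},\qquad m=\lambda\ell^{22},\qquad q=m^2\ell^{17},\qquad z=3q,\qquad D=z^{c_1},\\
M=m\ell^{10}D,\qquad b=qD=m\ell^7M,\qquad K=b^5\lambda^2.
\end{gather*}
All of these are bounded by fixed powers of $\ell$. Let $F$ be a $\kappa$-separable graph with $N\le\mu(V)/K$ vertices. We show that $F\prec G$. We may assume $N\ge2$. Then $K\le\mu(V)\le\Delta n$, so $b\le n$ and $\log_2(2b)\le\ell/4$.

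\paragraph{Step 1: clusters and cells.}
Call $S\subseteq V$ \emph{light} if $\partial(S)\le b$ and $\mu(S)\le b^2$. Single vertices are light, and every cut with at most $b$ edges has a light side. Let $g(x)=x\log_2(2x)$. Partition $V$ into light sets, called \emph{clusters}, so as to minimise $\sum_Xg(\partial(X))$. There are at least $\mu(V)/b^2\ge2b$ clusters, and each has $\partial(X)\ge1$.

Every cluster $X$ is well-linked. Otherwise it splits into two sets with $\omega$-values $0<x\le y$ which are joined by $s<x/\ell$ edges; this includes the case where $X$ is disconnected. We have $y+s\le x+y$ and $x+s\le\frac23(x+y)$, so both sets are light, and
\[
g(x+s)+g(y+s)\le g(x+y)+2s\log_2(2b)-x\log_2\tfrac32<g(x+y).
\]
This contradicts minimality. Minimality also shows that if a union $S$ of clusters is light, then
\begin{equation}\label{eq:merge}
\sum_{X\subseteq S}\partial(X)\le\ell\,\partial(S).
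\end{equation}

We divide the clusters into \emph{cells}. A cluster with $\partial(X)\le\ell D$ is a single cell. Any other cluster is partitioned into connected cells $Y$ with $D\le\omega(Y)\le\ell D$, so into at most $q$ cells. To do this, take a rooted spanning tree, repeatedly cut off a minimal subtree with $\omega\ge D$, and add the remainder to an adjacent piece. For a union of cells, $\omega$ denotes the sum over these cells, each measured in its own cluster.

Let $\Gamma$ be the following multigraph on the set of cells. It has a \emph{real} edge for every edge of $G$ between different clusters. In a cluster with $j\ge2$ cells, it also has $\lceil D/j\rceil$ \emph{virtual} edges between every two cells. Thus $\omega(Y)\le\deg_\Gamma(Y)\le3\omega(Y)\le3\ell D$. Write $\vol(S)$ for the sum of the degrees in $\Gamma$ over $S$. The total volume is between $2b$ and $3\Delta n\le2^\ell$. We need three properties of $\Gamma$.
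\begin{enumerate}[(a)]
\item\label{p:minor} Every subcubic minor of $\Gamma$ is a minor of $G$.
\item\label{p:exp} Every set $S$ of cells has $\partial_\Gamma(S)\ge\ell^{-3}\min\{b,\vol(S),\vol(\bar S)\}$.
\item\label{p:mu} Every set $S$ of cells has $\min\{\mu(S),\mu(\bar S)\}\le2b^2\,\partial_\Gamma(S)^\kappa$.
\end{enumerate}

For \ref{p:minor}, note that $\Gamma$ contains a subdivision of any subcubic minor. In each cell, mark the at most three vertices of $G$ which are ends of real edges of this subdivision, or an arbitrary vertex if there are none. A cluster contains at most $3q=z$ marked vertices. In each cluster with several cells, Lemma \ref{lem:key} replaces the cells by disjoint, connected and pairwise adjacent sets containing the same marked vertices. This realises all virtual edges in $G$.

For \ref{p:exp} and \ref{p:mu}, let $k=\partial_\Gamma(S)$, and let $S^*$ be the union of the clusters which have more than half of their cells in $S$. A cluster with $a$ cells in $S\triangle S^*$ contributes at least $aD/2$ virtual edges to the cut, and at most $a\ell D$ to $\omega(S\triangle S^*)$. Therefore
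\[
\omega(S\triangle S^*)\le2\ell k\qquad\text{and}\qquad\partial_G(S^*)\le2\ell k.
\]
At most $k$ clusters are split, so $\mu(S\triangle S^*)\le kb^2$. Hence $\min\{\mu(S),\mu(\bar S)\}\le(2\ell k)^\kappa+kb^2$, which gives \ref{p:mu}. If $k<b/\ell^3$, then $S^*$ or its complement is light. In the first case \eqref{eq:merge} gives $\vol(S)\le3(2\ell^2k+2\ell k)\le\ell^3k$. In the second case the same bound holds for $\vol(\bar S)$. This proves \ref{p:exp}.

\paragraph{Step 2: covering $\Gamma$ by complete minors.}
In this step all edges and boundaries refer to $\Gamma$. Call a model of $K_m$ \emph{balanced} if each branch set has volume between $M$ and $2M$. We claim that
\begin{equation}\label{eq:balanced}
\text{every set $S$ with $\partial(S)<\ell^{-4}\vol(S)$ contains a balanced model.}
\end{equation}

We first pass to an expander, in the manner of Koml\'os and Szemer\'edi \cite{KSz}. Let $\rho(x)=\ell^{-4}(2-\ell^{-1}\log_2x)$, which lies between $\ell^{-4}$ and $2\ell^{-4}$ for $1\le x\le2^\ell$. Take a minimal non-empty $U_0\subseteq S$ with $\partial(U_0)\le\rho(v)v$, where $v=\vol(U_0)$. By \ref{p:exp} we have $v\ge b$. For $A\subseteq U_0$ with $\vol(A)\le v/2$, minimality gives
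\[
2e(A,U_0\setminus A)=\partial(A)+\partial(U_0\setminus A)-\partial(U_0)\ge\ell^{-5}\vol(A).
\]
So $e(A,U_0\setminus A)\ge\beta\,\vol(A)$, where $\beta=\ell^{-6}$.

Now we use the partition argument of \cite{PRS,KN}. Consider partitions $U_0=Z\cup T_1\cup\dots\cup T_j\cup U$ with $j\le m$ in which
\begin{itemize}
\item the sets $T_i$ are connected, pairwise adjacent, and have volume between $M$ and $2M$;
\item $\vol(Z)\le2v/3$ and $e(Z,U)\le\frac\beta4\vol(Z)$.
\end{itemize}
Choose one which maximises $|Z|$, and subject to that $j$. Suppose that $j<m$. We have
\[
\tfrac\beta2\vol(Z)\le e(Z,U_0\setminus Z)\le\tfrac\beta4\vol(Z)+2mM,
\]
so $\vol(Z)\le8mM/\beta\le v/10$ and $\vol(U)\ge v/2$. Every $T_i$ has a neighbour in $U$, since otherwise we could move it to $Z$. For the same reason, every $A\subseteq U$ with $\vol(A)\le\vol(U)/2$ has $e(A,U\setminus A)\ge\frac\beta4\vol(A)$.

Thus the volume of a ball in $\Gamma[U]$ grows by a factor of at least $1+\beta/4$ per step, until it exceeds $\vol(U)/2$. Any two cells of $U$ are therefore joined in $\Gamma[U]$ by a path with at most $\ell^8$ cells. Join one cell of $U$ by such paths to a neighbour of each $T_i$. The result is a connected set of volume at most $m\ell^8\cdot3\ell D\le M$. Add adjacent cells of $U$ until the volume reaches $M$, and call the set $T_{j+1}$. This contradicts the choice of $j$, and proves \eqref{eq:balanced}.

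Take a maximal family of disjoint balanced models, and let $R$ be the set of uncovered cells. By \eqref{eq:balanced} the family is not empty, and $\vol(A)\le\ell^4\partial(A)$ for all $A\subseteq R$. Regard each branch set as one sink, and give each cell of $R$ a supply equal to its degree. By the max-flow min-cut theorem, all supplies can be sent to the sinks with at most $\ell^4$ units on each edge. Each cell and each sink then handles at most $2\ell^4M$ units. Theorem \ref{thm:confluent} extends the branch sets to connected sets of volume at most $\ell^6M$ which partition $V(\Gamma)$.

Call these sets \emph{parts}, and call the union of the $m$ parts of one model a \emph{block}. The parts within a block are pairwise adjacent. A block has volume between $mM$ and $m\ell^6M\le b$. It therefore has at most $b$ cells and $\mu$-weight at most $b^3$. In particular, there are at least two blocks.

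\paragraph{Step 3: a line graph.}
Contract every block to a vertex and delete loops. By \ref{p:exp}, the resulting multigraph has edge-connectivity at least $mM/\ell^3$. We thin it out in two rounds, so that every part is left with at most one edge.

First keep each edge independently with probability $1/M$. By Lemma \ref{lem:sample} and Chernoff's bound, there is an outcome in which every cut keeps at least a $1/(2M)$ fraction of its edges and every part meets at most $2\ell^6$ kept edges.

Next, let each part independently choose one of its kept edges uniformly at random, if it has any. Retain the edges which are chosen at both ends. Each edge is retained with probability at least $1/(4\ell^{12})$. Among any $k$ edges there are at least $k/(4\ell^6)$ with no part in common, and these are retained independently. So Lemma \ref{lem:sample} applies again.

We obtain a multigraph $H$ on the blocks, with at most $n$ edges, such that
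\[
\partial_H(S)\ge\frac{\partial_\Gamma(S)}{64\ell^{18}M}\ge\frac{\partial_\Gamma(S)}{\ell^{19}M}
\]
for every set $S$ of blocks. Its edge-connectivity is at least $m/\ell^{22}=\lambda$. Since $\ell^{19}M\le b$, property \ref{p:mu} gives
\begin{equation}\label{eq:H}
\min\{\mu(S),\mu(\bar S)\}\le b^5\,\partial_H(S)^\kappa.
\end{equation}
Assign to each edge of $H$ the union of the two parts which it joins. These sets are connected and disjoint, and two of them are adjacent whenever the edges meet a common block. Hence $L(H)\prec\Gamma$. By \ref{p:minor}, it remains to show that $F\prec L(H)$.

\paragraph{Step 4: embedding.}
We lay out $F$ along a decomposition tree, as in the work of Bhatt and Leighton \cite{BL}. Order $V(H)$ as in Lemma \ref{lem:route}. In this order, assign to its vertices consecutive segments of $(0,\mu(V)]$ whose lengths are their weights. Let $x_1,\dots,x_N$ be the ordering which shows that $F$ is $\kappa$-separable. Identify $x_i$ with the vertex whose segment contains the point $iK$. These vertices are distinct, as all weights are at most $b^3<K$.

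Let $F'$ be $F$ together with the edges $x_ix_{i+1}$, and let $F^+$ be $F'$ with every edge doubled. An interval of $s$ vertices $x_i$ sends out at most $84s^{1/\kappa}$ edges of $F^+$. Let $I$ be a proper non-empty interval of $V(H)$, and let $w=\min\{\mu(I),\mu(\bar I)\}$. The vertices $x_i$ on the lighter side form at most two intervals, each of size at most $w/K+1$. By \eqref{eq:H} we have $(w/K)^{1/\kappa}\le\partial_H(I)/\lambda$, and we also have $1\le\partial_H(I)/\lambda$. Therefore
\[
\partial_{F^+}(I)\le168\left((w/K)^{1/\kappa}+1\right)\le\frac{336}{\lambda}\,\partial_H(I)\le\frac{\partial_H(I)}{\ell^{c_2}}.
\]
By Lemma \ref{lem:route}, $F^+$ is routable in $H$.

Each edge $xy$ of $F'$ now corresponds to two paths from $x$ to $y$. Give one of them to $x$ and the other to $y$, and let $T_x$ be the set of all edges on the paths given to $x$. The sets $T_x$ are non-empty, disjoint and connected in $L(H)$. If $xy\in E(F)$, then both $T_x$ and $T_y$ contain an edge at $x$, so they are adjacent in $L(H)$. Thus $F\prec L(H)$.
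\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:flat}]
The upper bounds are Lemma \ref{lem:upper}. For the lower bound in Theorem \ref{thm:flat}, let $K=(r\Delta\log n)^C$, with $C$ from Theorem \ref{thm:general}. We may assume $\sigma(G)^2\ge2K$. Let $t$ be the largest power of $2$ with $2t^2\le\sigma(G)^2/K$. Theorem \ref{thm:general} with $\kappa=2$ and Lemma \ref{lem:grid} give $\ccl(G)\ge t\ge\sigma(G)/\sqrt{8K}$. Theorem \ref{thm:main} follows from Theorem \ref{thm:flat} and Lemma \ref{lem:seven}.
\end{proof}

\section{Concluding remarks}

We have shown that sparse cuts and flat walls are, up to a polylogarithmic factor, the only obstructions to a large complete minor in a graph of bounded degree. The exponent $C$ is enormous, mostly because of Theorem \ref{thm:walls}, and we have not tried to reduce it. For expanders themselves, the bounds in \cite{KN,LXZ} are more precise than ours. We do not know whether any loss is needed in the first part of Corollary \ref{cor:iso}.

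\begin{question}
Let $\Delta$ and $\eps>0$ be fixed. Let $G$ be a $7$-connected graph with $n$ vertices and maximum degree at most $\Delta$, in which $\partial(S)\ge\eps\sqrt{|S|}$ whenever $|S|\le n/2$. Must $\ccl(G)=\Omega(\sqrt n)$?
\end{question}

Our results say nothing once $\Delta$ exceeds a small power of $n$. The example after Theorem \ref{thm:main} shows that some such restriction is unavoidable. It would be interesting to find a version for regular graphs of arbitrary degree, presumably with vertex cuts in place of edge cuts.

Finally, the algorithm in Corollary \ref{cor:alg} estimates $\ccl(G)$ but does not produce a model. The clusters and crumbs in our proof are chosen by exact minimisation. To find the model in polynomial time, one would have to replace these choices by local improvements based on approximate sparsest cuts. We have not carried this out.

\end{document}
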